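# Constant-Depth Algebraic Proofs Beyond Multilinearity: Hard CNFs for Every Constant Individual Degree

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove superpolynomial lower bounds for refuting CNF formulas in the constant-depth Ideal Proof System (IPS) of bounded individual degree, over fields of characteristic zero.

- **Hard CNFs.** One explicit family of CNFs requires refutations of size $n^{(\log n)^{\Omega(1)}}$ at every constant depth and every constant individual degree. This answers, for constant individual degree, a question of Hakoniemi, Limaye and Tzameret [HLT26].
- **Lifted subset sum.** The same bound holds for the instance of [GHT22, HLT24]. A lower bound for this instance was stated in [HLT24], but we show that the argument given there fails from individual degree two onwards.
- **A direct-sum theorem for rank.** Both results come from a lower bound for products of Fourier matrices. It rules out sums in which each term has low rank in just one factor, with a factorisation that may depend arbitrarily on the other factors.

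The proof uses the mean-width spectral points recently constructed by OpenAI [Ope26c].

## 1 Introduction

### 1.1 Strong Algebraic Proofs and Boolean Instances

The Ideal Proof System of Grochow and Pitassi [GP18] measures an algebraic refutation by its circuit size. In its linear form, a refutation of the equations $f_i=0$ is a polynomial identity

$$\sum_i g_if_i+\sum_k h_k(x_k^2-x_k)=1. \tag{1}$$

A clause $C$ is represented by the product $f_C$ of its negated literals.

We call (1) a **$(\delta,\Delta)$-refutation of size $S$** if every $g_i$ has individual degree at most $\delta$ and a circuit of size at most $S$ and product-depth at most $\Delta$. The degree bound applies only to the output of the circuit. The polynomials $h_k$ are unrestricted.

**Earlier lower bounds.** Forbes, Shpilka, Tzameret and Wigderson [FSTW21] introduced the functional method: refuting a single equation $f=0$ requires computing $1/f$ on the Boolean cube. Govindasamy, Hakoniemi and Tzameret [GHT22] combined it with the circuit lower bounds of Limaye, Srinivasan and Tavenas [LST21] to handle $(1,\Delta)$-refutations of a lifted subset sum. An extension to individual degree $\mathrm{poly}(\log\log n)$ is stated in [HLT24]. Positive characteristic is treated in [BLRS25, EGLT26].

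None of these instances is a CNF, and [HLT24] proves a barrier to reaching CNFs from a single hard equation. Hard CNFs for IPS over read-once oblivious branching programs were found in [HLT26], which leaves open the case of constant depth and low individual degree.

### 1.2 The Obstacle at Individual Degree Two

A function on the cube determines one multilinear polynomial, to which a circuit lower bound can be applied. At individual degree two it does not determine the polynomial. For this reason even the recently announced separation of VP from VNP [Ope26b] does not directly apply.

Moreover, the matrices used in [LST21, GHT22] test equality of two strings that have been cut into blocks in different ways. A small constant-depth formula performs this test if it may read each block twice. Section 7 turns this observation into a counterexample to the intermediate lemmas of [HLT24].

### 1.3 Results and Techniques

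**Theorem 1 (Hard CNFs).** *There are unsatisfiable CNFs $\Psi_n$, constructible in time $\mathrm{poly}(n)$, with the following property. For all $\delta,\Delta\ge1$ there is $\varepsilon>0$ such that, for large $n$, every $(\delta,\Delta)$-refutation of $\Psi_n$ over a field of characteristic zero has size at least $n^{(\log n)^\varepsilon}$.*

**Theorem 2 (Lifted subset sum).** *For all $\delta,\Delta\ge1$ there is $\varepsilon>0$ such that the following holds for large $n$ in characteristic zero. If*

$$\sum_{i,j,k,l\in[n]}z_{ijkl}x_ix_jx_kx_l-\beta$$

*has no Boolean root, then its $(\delta,\Delta)$-refutations have size at least $n^{(\log n)^\varepsilon}$.*

The one recent result we use without proof is Theorem 2.4, from the preprint [Ope26c]. We treat constant $\delta$ only. We do not recover the $\mathrm{poly}(\log\log n)$ range stated in [HLT24], and unrestricted individual degree remains open.

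**Proof overview.** We run $r=O(\delta\Delta)$ rank tests at widely separated scales. A circuit that reads each block $\delta$ times in product-depth $\Delta$ is a sum of terms, each of which fails at least one test (Section 4).

Different terms may fail different tests, and a term has low rank only after the inputs of the other tests are fixed. Subadditivity of rank says nothing about such a sum. In Section 3 we place the inputs of the tests on wide sheets in $\mathbb R^r$. Under the mean-width measure, revealing the inputs of the other tests is then almost free, while failing one test causes a definite loss.

Section 5 deduces Theorem 2. Section 6 deduces Theorem 1 by lifting $r$ Nullstellensatz degree lower bounds at once.

**Sources of the ideas.** Splitting a computation that reads its inputs few times goes back to work on branching programs such as [BRS93]. Unbalanced partitions are used in [FKS16, LST21]. Multiplying a refutation by a lifted dual witness follows Pitassi and Robere [PR18]; its use for IPS is credited to Sokolov in [HLT26].

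Lemma 3.3 uses Strassen's degeneration by quadratic weights [Str87]. Its guess-and-check step is modelled on OpenAI's proof of $\omega\le9/4$ [Ope26a]. Inequalities of this type may also be implicit in [Ope26c].

## 2 Preliminaries

### 2.1 Notation and Circuits

Logarithms are to base two. Circuits have unbounded fan-in, and sum gates compute linear combinations. The constants in a refutation generate a field that embeds in $\mathbb C$, so we work over $\mathbb C$.

A *block* $B$ with alphabet $\Sigma$ is a set of variables $\{x_{B,w}:w\in\Sigma\}$. A *one-hot input* sets exactly one variable of each block to $1$ and the rest to $0$. It thereby gives each block a value in its alphabet.

A polynomial is *set-multilinear* in a family of disjoint sets of variables if each monomial contains exactly one variable from each set. A circuit is set-multilinear if each gate is set-multilinear in some subfamily.

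**Lemma 2.1 ([LST21]).** *Suppose a set-multilinear polynomial in $E$ sets of at most $N$ variables each has a circuit of size $S$ and product-depth $\Delta$. Then it has a set-multilinear circuit of size $(E^ENS)^{O(1)}$ and product-depth at most $2\Delta$.*

### 2.2 Nullstellensatz Degree

Tseitin formulas on cubic expanders, padded with unused variables, give the following.

**Lemma 2.2 ([Gri98, BGIP01]).** *There are $\gamma_0\in(0,1)$ and polynomial-time constructible unsatisfiable 3-CNFs $F_n$, with $n$ variables and $O(n)$ clauses, such that for large $n$ no identity $\sum_{C\in F_n}P_Cf_C=1$ holds on $\{0,1\}^n$ with all $\deg P_C\le\gamma_0n$.*

For $z\in\{0,1\}^n$ put $y_v=1-2z_v$ and $y^T=\prod_{v\in T}y_v$. The $y^T$ form an orthogonal basis of the functions on the cube.

**Corollary 2.3.** *For large $n$ there is $\alpha:\{0,1\}^n\to\mathbb C$ such that the coefficient of $y^{[n]}$ in $\alpha$ is $1$, and for every $C\in F_n$ the function $f_C\alpha$ is a combination of monomials $y^T$ with $n-|T|>\gamma_0n$.*

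*Proof.* By Lemma 2.2 there is $\mu$ with $\sum_z\mu(z)=1$ and $\sum_z\mu(z)P(z)f_C(z)=0$ whenever $\deg P\le\gamma_0n$. Put $\alpha=2^n\mu\,y^{[n]}$. Its top coefficient is $1$. The coefficient of $y^T$ in $f_C\alpha$ is $\sum_z\mu f_C\,y^{[n]\setminus T}$, which vanishes when $n-|T|\le\gamma_0n$. ∎

### 2.3 Tensors and Mean Width

Let $\mathcal P\subset\mathbb R^r$ be a finite set of *sites*. A tensor on $\mathcal P$ is an element of $\bigotimes_{p\in\mathcal P}V_p$, where the $V_p$ are finite-dimensional complex spaces. A *restriction* applies a linear map at each site. Direct sums and Kronecker products are taken site by site.

For nonempty $A\subseteq\mathcal P$, let $|a\rangle_A$ be the basis tensor in which every site of $A$ holds the value $a$ and the other sites are trivial. The *label* with $M$ values on $A$ is

$$\langle A;M\rangle=\sum_{a=1}^M|a\rangle_A .$$

A *spectral point* [Str88] is a nonnegative function on tensors that does not increase under restriction, is additive under direct sums, is multiplicative under Kronecker products, and takes the value $M$ on $\langle\mathcal P;M\rangle$.

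Let $\xi$ be a standard Gaussian vector in $\mathbb R^r$, and put

$$W(A)=\mathbb E\max_{x\in A}\langle\xi,x\rangle .$$

Up to a factor depending only on $r$, this is the mean width of the convex hull of $A$.

**Theorem 2.4 (OpenAI [Ope26c]; we follow the formulation in [Out26, Appendix A]).** *For every finite $\mathcal P\subset\mathbb R^r$ with at least two points, there is a spectral point $\lambda$ such that $\lambda(\langle A;M\rangle)=M^{W(A)/W(\mathcal P)}$ for all nonempty $A\subseteq\mathcal P$ and all $M\ge1$.*

Write $H=W(\mathcal P)\log\lambda$. Then $H$ is monotone under restriction and additive under Kronecker products, and

$$H(\langle A;M\rangle)=W(A)\log M.$$

Fix a basis at each site. An integer function on the support of a tensor is *local* if it is a sum of integer functions, each depending on the basis vector at one site.

**Lemma 2.5.** *Let $\phi$ be local, and let $T_{\phi=c}$ be the part of $T$ supported where $\phi=c$.*

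1. *$H(T_1+\dots+T_k)\le\max_iH(T_i)+W(\mathcal P)\log k$.*
2. *If $\phi$ takes at most $k$ values on the support, then $H(T_{\phi=c})\le H(T)+W(\mathcal P)\log k$.*
3. *If $\phi\ge0$ on the support, then $H(T_{\phi=0})\le H(T)$.*

*Proof.* A sum is a restriction of the direct sum, which gives (1).

For $x\ne0$, the tensor $\sum_cx^cT_{\phi=c}$ is a restriction of $T$. By interpolation at $x=1,2,\dots,2^{k-1}$, each $T_{\phi=c}$ is a sum of $k$ restrictions of $T$. This gives (2).

For (3), suppose $\phi\le D$. Apply (2) to $T^{\otimes N}$ and the sum of the $N$ copies of $\phi$. This gives $NH(T_{\phi=0})\le NH(T)+W(\mathcal P)\log(DN+1)$. Divide by $N$ and let $N\to\infty$. ∎

## 3 A Direct-Sum Theorem for Rank

Fix integers $r,m\ge2$ and $\ell,n_1,\dots,n_r\ge1$. Put

$$\nu=\sum_jn_j,\qquad N_j=n_j\ell,\qquad q=m^\ell,\qquad\omega=e^{2\pi i/m}.$$

We consider complex functions of vectors $a_j,b_j\in\mathbb Z_m^{N_j}$, for $j\in[r]$. The hard function is

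$$\chi(a,b)=\prod_{j=1}^r\omega^{\langle a_j,b_j\rangle}.$$

**Definition 3.1.** A *split of margin $\gamma$* is a triple $(j,I,J)$ with $j\in[r]$, $I,J\subseteq[N_j]$ and $|I|+|J|\ge(1+\gamma)N_j$. A function has *rank at most $R$* at this split if it equals $\sum_{k=1}^Ru_kv_k$, where

- no $u_k$ depends on the entries of $b_j$ in $J$, and
- no $v_k$ depends on the entries of $a_j$ in $I$.

Both factors may depend on all remaining inputs.

**Theorem 3.2 (Direct sum).** *For every $r\ge2$ and $\gamma>0$ there are $\eta,C>0$ with the following property. Suppose all $n_j\ge C$ and $\log m\ge\nu^7$. If $\chi=F_1+\dots+F_k$, and each summand has rank at most $q^{\eta n_j^{1/r}}$ at some split $(j,I,J)$ of margin $\gamma$, then $k\ge2^\ell$.*

### 3.1 A Fourier Matrix between Two Sheets

For disjoint nonempty $A,B\subseteq\mathcal P$ define

$$\Gamma(A,B)=\sum_{a,b\in\mathbb Z_m}\omega^{ab}|a\rangle_A|b\rangle_B .$$

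Fourier transforms at the sites of $A$, or at the sites of $B$, give two equivalent forms. In each, the tensor is the sum of all the configurations described, up to a nonzero scalar.

- **Form I.** Each $x\in A$ holds some $u_x\in\mathbb Z_m$, and every site of $B$ holds $\sum_xu_x$.
- **Form II.** Each $x\in B$ holds some $y_x\in\mathbb Z_m$, and every site of $A$ holds $\sum_xy_x$.

Likewise, $\langle A;m\rangle$ is equivalent to the tensor in which the sites of $A$ hold values summing to zero.

**Lemma 3.3.** *Suppose $0\in B$, $p\in A$ and $-p\in\mathcal P\setminus(A\cup B)$. Put $B'=B\cup\{-p\}$. Then*

$$H(\Gamma(A,B'))\ge H(\Gamma(A,B))+\big(W(B')-W(B)\big)\log m-2W(\mathcal P)\log\big(|A|(|B|+1)\big).$$

*Proof.* Consider

$$Z=\Gamma(A,B')\otimes\langle B\cup\{p\};m\rangle\otimes\langle A;m\rangle\otimes\langle B\cup\{p\};m\rangle .$$

*Step 1: change of coordinates.* Put the first factor in Form I, with $b$ the value held on $B'$. Let $b'$ and $a$ be the values of the second and third factors. Write the fourth factor as values $y_x$ summing to zero.

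The site $p$ replaces $u_p$ by $u_p-b'$ and replaces $y_p$ by $w=y_p+a$. Each site of $B$ replaces $b'$ by $c=b-b'$. The sites now hold the following data.

| Site | Data |
|---|---|
| $x\in A\setminus\{p\}$ | $u_x,\ a$ |
| $p$ | $u_p,\ a,\ w,\ b-c$ |
| $x\in B$ | $y_x,\ c,\ b$ |
| $-p$ | $b$ |

The only constraints are $\sum_{x\in A}u_x=c$ and $\sum_{x\in B}y_x+w=a$ in $\mathbb Z_m$. Think of $w$ as a guess by $p$ of the value $c$. Let $Z'$ be the part of $Z$ where $w=c$.

*Step 2: checking the guess.* Represent residues by $0,\dots,m-1$. Over the integers,

$$\sum_{x\in A}u_x=c+\kappa m,\qquad\sum_{x\in B}y_x+w=a+\kappa'm .$$

The functions $\kappa m$ and $\kappa'm$ are local and take at most $|A|$ and $|B|+1$ values respectively. On the part of $Z$ with fixed $\kappa,\kappa'$ we have

$$cw=\sum_{x\in A}au_x-\kappa ma+\kappa'mc-\sum_{x\in B}cy_x .$$

Every term on the right is known at a single site. Hence $(c-w)^2$ is local on this part. Apply Lemma 2.5(2) to fix $\kappa$ and $\kappa'$, apply (3) to $(c-w)^2$, and apply (1) to sum over $\kappa,\kappa'$. We obtain

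$$H(Z')\le H(Z)+2W(\mathcal P)\log\big(|A|(|B|+1)\big).$$

*Step 3: identifying $Z'$.* In $Z'$ the site $p$ knows $c$, and hence $b$. It replaces $u_p$ by $u_p-c$, and the site $0$ replaces $y_0$ by $y_0+c$. The constraints become $\sum u_x=0$ and $\sum y_x=a$, while $b$ and $c$ are free. Thus $Z'$ is equivalent to

$$\langle A;m\rangle\otimes\Gamma(A,B)\otimes\langle B\cup\{p\};m\rangle\otimes\langle B\cup\{p,-p\};m\rangle,$$

with $\Gamma(A,B)$ in Form II.

For each $\xi$, at least one of $\pm\langle\xi,p\rangle$ is at most $0$, and $0\le\max_{x\in B}\langle\xi,x\rangle$. Therefore

$$W(B\cup\{p,-p\})-W(B\cup\{p\})=W(B')-W(B).$$

Substituting the two factorisations into Step 2 and cancelling common labels proves the lemma. ∎

### 3.2 Placing the Tests

Put $L_j=n_j^{1/r}$ and $t=\nu^{-4}$. With $e_1,\dots,e_r$ the standard basis, define

$$A_j=\{e_j\pm L_je_i:i\ne j\},\qquad B_j=(-A_j)\cup\{0\},\qquad\mathcal P=\bigcup_j\big(A_j\cup B_j\cup\{te_j\}\big).$$

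Every site has norm at most $2\sqrt\nu$, so $W(\mathcal P)\le\nu$ when $C$ is large.

Associate with a function $F$ the tensor

$$\mathcal T(F)=\sum_{a,b}F(a,b)\bigotimes_j|a_j\rangle_{A_j}|b_j\rangle_{B_j}.$$

This map is linear. Set

$$H_0=\sum_jN_j\big(W(A_j\cup\{0\})+W(B_j)\big)\log m .$$

**Lemma 3.4.** $H(\mathcal T(\chi))\ge H_0-O_r(\nu^2\ell)$.

*Proof.* By Form II, $\Gamma(A_j,\{0\})$ is equivalent to $\langle A_j\cup\{0\};m\rangle$. Add the $2(r-1)$ points of $-A_j$ one at a time using Lemma 3.3. The widths telescope, giving

$$H(\Gamma(A_j,B_j))\ge\big(W(A_j\cup\{0\})+W(B_j)\big)\log m-O_r(\nu).$$

Now use $\mathcal T(\chi)=\bigotimes_j\Gamma(A_j,B_j)^{\otimes N_j}$. ∎

### 3.3 Low Rank at One Split Causes a Loss

Let

$$M_i=\max_{x\in A_i}\langle\xi,x\rangle=\xi_i+L_i\max_{k\ne i}|\xi_k|,\qquad\rho_i=\mathbb E\big[|\xi_i|\mathbf 1_{M_i<0}\big].$$

Given $\xi_i=-x<0$, the event $M_i<0$ has probability $\Pr[|\xi_1|<x/L_i]^{r-1}$. This is at most $(x/L_i)^{r-1}$, and at least $(0.4x/L_i)^{r-1}$ when $x\le1$. So $\rho_i=\Theta_r(L_i^{1-r})$, and there are $c_1,c_2>0$ depending only on $r$ with

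$$n_i\rho_i\ge c_1n_i^{1/r},\qquad n_i\rho_i/L_i\le c_2. \tag{2}$$

The first quantity will be the saving from failing test $i$. The second will be the cost of revealing its inputs to another test.

**Lemma 3.5.** *Let $h=te_j$, $\zeta=2t^{5/4}$ and $D_i(x)=W(A_i\cup\{0,x\})-W(A_i\cup\{0\})$. Then*

$$W(A_j\cup\{h\})-W(A_j\cup\{0\})\le-t\rho_j+\zeta,$$

$$D_j(h)\le\zeta,\qquad D_j(-h)\le t\rho_j+\zeta,\qquad D_i(\pm h)\le t\rho_i/L_i+\zeta\quad(i\ne j).$$

*Proof.* For real $M$ and $x$,

$$\big|\max(M,x)-\max(M,0)-x\mathbf 1_{M<0}\big|\le|x|\,\mathbf 1_{|M|\le|x|}.$$

Apply this with $M=M_j$ and $x=t\xi_j$ for the first inequality. For the others use $M=M_i$ or $M_j$, and $x=\max(\pm t\xi_j,0)$.

When $M_i<0$ we have $\xi_i<0$, and also $|\xi_j|\le|\xi_i|/L_i$ if $i\ne j$. Taking expectations gives the stated main terms.

It remains to bound the error. The variable $M_i$ is a standard Gaussian plus an independent variable, so $\Pr[|M_i|\le s]\le s$. Hence

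$$\Pr[|M_i|\le t|\xi_j|]\le\sqrt t+\Pr[|\xi_j|>t^{-1/2}]\le2\sqrt t .$$

By Cauchy–Schwarz, the expected error is at most $t(2\sqrt t)^{1/2}\le\zeta$. ∎

**Lemma 3.6.** *Let $\eta=\gamma c_1/2$ and let $C$ be large enough. If $F$ has rank at most $q^{\eta n_j^{1/r}}$ at a split $(j,I,J)$ of margin $\gamma$, then $H(\mathcal T(F))\le H_0-2t\ell\log m$.*

*Proof.* Write $F=\sum_{k\le R}u_kv_k$ and let $h=te_j$. Take the Kronecker product of one label for each input entry, placed as below. The last column bounds the change in width from the corresponding term of $H_0$. It follows from Lemma 3.5 and $B_i=-(A_i\cup\{0\})$.

| Entry | Sites | Change in width |
|---|---|---|
| of $a_j$, in $I$ | $A_j\cup\{h\}$ | $-t\rho_j+\zeta$ |
| of $a_j$, outside $I$ | $A_j\cup\{0,h\}$ | $\zeta$ |
| of $b_j$, in $J$ | $B_j$ | $0$ |
| of $b_j$, outside $J$ | $B_j\cup\{h\}$ | $t\rho_j+\zeta$ |
| of $a_i$, $i\ne j$ | $A_i\cup\{0,h\}$ | $t\rho_i/L_i+\zeta$ |
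| of $b_i$, $i\ne j$ | $B_i\cup\{h\}$ | $t\rho_i/L_i+\zeta$ |

Include also the label $\langle\{0,h\};R\rangle$ for the index $k$. Its width is at most $t$.

The site $h$ sees $k$ and every input of $u_k$. It maps its basis vector to the scalar $u_k(a,b)$. The site $0$ sees $k$, all of $b$, and every input of $v_k$. It maps its basis vector to $v_k(a,b)|b\rangle$. This restriction produces $\mathcal T(F)$.

We have $|I|-(N_j-|J|)\ge\gamma N_j$, and there are $2\nu\ell$ entries in all. Therefore

$$\frac{H(\mathcal T(F))-H_0}{t\ell\log m}\le-\gamma n_j\rho_j+2\sum_{i\ne j}\frac{n_i\rho_i}{L_i}+4\nu t^{1/4}+\eta n_j^{1/r}.$$

By (2), the right side is at most $-\tfrac12\gamma c_1n_j^{1/r}+2rc_2+4$. This is at most $-2$ for large $C$. ∎

*Proof of Theorem 3.2.* Lemmas 2.5(1), 3.4 and 3.6 give

$$\nu\log k\ge W(\mathcal P)\log k\ge2\nu^{-4}\ell\log m-O_r(\nu^2\ell)\ge\nu^3\ell$$

for large $C$. Hence $\log k\ge\ell$. ∎

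## 4 Decomposing Circuits of Bounded Individual Degree

### 4.1 Parameters and Blocks

For integers $r,K\ge2$ set

$$n_0=1,\qquad n_j=(Kn_{j-1})^r,\qquad\nu=\sum_{j=1}^rn_j,$$

$$d=K\nu,\qquad\ell=3d,\qquad m=2^{\nu^7},\qquad q=m^\ell .$$

For fixed $r$, the number $\log q=3K\nu^8$ is a polynomial in $K$.

Cut $a_j$ and $b_j$ into consecutive segments $a_{j,v},b_{j,v}\in\mathbb Z_m^\ell$, for $v\in[n_j]$. Introduce also *shifts* $s_{j,v}\in\mathbb Z_m$. We encode $(a,b,s)$ in two kinds of blocks.

- There are $n_j$ **left blocks of level $j$**. The $v$-th has value $(a_{j,v},s_{j,v})$.
- There are $d$ **right blocks**. Cut each $b_j$ a second time, into $d$ equal parts. The value of the $k$-th right block consists of the $k$-th part of every $b_j$.

There are at most $2d$ blocks, and every alphabet has size at most $q^2$.

From now on fix $\delta$, $\Delta$ and

$$r=\lceil16\delta\Delta/\gamma_0\rceil,$$

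and let $K$ be large. Implied constants may depend on $\delta$ and $\Delta$, but not on $K$. Both $2^{O(d\log d)}$ and $m^\nu$ are at most $q^{O(1)}$.

### 4.2 Every Term Fails a Test

**Lemma 4.1.** *Let $g$ be a polynomial in the block variables of individual degree at most $\delta$, with a circuit of size $S$ and product-depth $\Delta$. On one-hot inputs, $g$ is a sum of $q^{O(1)}$ functions of the following kind. For some $j\in[r]$ and some set $\mathcal Z$ of at most $\gamma_0d/2$ right blocks, the function is a sum of $(Sq)^{O(n_{j-1})}$ products $uv$, where*

- *$u$ depends on no right block outside $\mathcal Z$, and*
- *$v$ depends on no left block of level $j$.*

*Proof.* *Step 1: polarisation.* A monomial of $g$ with degree greater than $\delta$ in a block contains two variables of that block, so it vanishes on one-hot inputs. It suffices to treat the at most $(\delta+1)^{2d}$ components $g_e$ that are homogeneous of degree $e_B\le\delta$ in each block $B$. Let $E=\sum_Be_B\le2\delta d$. The case $E=0$ is trivial.

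The total degree of $g$ is $q^{O(1)}$. By interpolation, its degree-$E$ homogeneous part $g^{(E)}$ has a circuit of size $Sq^{O(1)}$ and product-depth $\Delta$.

Introduce $e_B$ copies $x^{(B,k)}$ of each block $B$, and call these $E$ copies *slots*. Define

$$P=\sum_{U\subseteq\text{slots}}(-1)^{E-|U|}\,g^{(E)}\Big(x_B:=\sum_{k:(B,k)\in U}x^{(B,k)}\Big).$$

The alternating sum keeps exactly the monomials that use every slot. So $P$ is set-multilinear. Identifying the copies of each block turns $P$ into $(\prod_Be_B!)\,g_e$.

By Lemma 2.1, $P$ has a set-multilinear circuit of size $S'=(Sq)^{O(1)}$ and product-depth at most $2\Delta$. After merging sums and inserting unary gates, we may assume that it alternates sum and product layers, with exactly $2\Delta$ product layers and with sums at the top and bottom.

*Step 2: shapes.* A *shape* is a chain of $2\Delta+1$ partitions of the slots, each refining the previous one. It starts with the one-part partition and ends with the partition into singletons. There are at most $E^{2\Delta E}=q^{O(1)}$ shapes.

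At each sum gate, group the children according to the partition induced by their factors, and decompose those factors recursively. This gives $P=\sum_\sigma P_\sigma$, summed over shapes. Here $P_\sigma$ is a sum of at most $S'$ products over the second partition of $\sigma$. Each factor is in turn a sum of at most $S'$ products over the next partition of its slots, and so on.

*Step 3: choosing a scale.* Fix $\sigma$. For $0\le j\le r$ put

$$\tau_j=\frac{\gamma_0d}{4\delta n_j}.$$

These numbers decrease, and they are at least $1$ for large $K$. For $j\in[r]$, let $\Pi_j$ be the partition of the slots into the maximal parts occurring in $\sigma$ that have size at most $\tau_{j-1}$. Call a part of $\Pi_j$ *large* if its size exceeds $\tau_j$.

A slot belongs to at most $2\Delta$ non-singleton parts of $\sigma$, and the intervals $(\tau_j,\tau_{j-1}]$ are disjoint. So a slot lies in a large part of $\Pi_j$ for at most $2\Delta$ values of $j$. Choose $j$ for which the number of slots in large parts is at most

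$$2\Delta E/r\le\gamma_0d/4 .$$

At most $\delta n_j$ parts of $\Pi_j$ contain a slot of a left block of level $j$. Together they contain at most

$$\gamma_0d/4+\delta n_j\tau_j=\gamma_0d/2$$

slots. Let $\mathcal Z$ be the set of right blocks with a slot in one of these parts.

*Step 4: expansion.* Expand the sums in $P_\sigma$ at all parts of size greater than $\tau_{j-1}$. Counted over all layers, the number of such parts is at most $2\Delta E/\tau_{j-1}=O(n_{j-1})$. So $P_\sigma$ is a sum of $(S')^{O(n_{j-1})}$ products over $\Pi_j$.

In each product, let $u$ collect the factors whose parts contain a slot of a left block of level $j$, and let $v$ collect the rest. Identifying the copies of each block finishes the proof. ∎

We will apply Theorem 3.2 in the following form.

**Corollary 4.2.** *Suppose $\chi$ is a sum of $q^{O(1)}$ functions, each of rank $(Sq)^{O(n_{j-1})}$ at some split $(j,I,J)$ of margin $\gamma_0/2$. Suppose each $I$ consists of the entries of $a_j$ in a set of left blocks, and each $J$ consists of the entries of $b_j$ in a set of right blocks. Then $S\ge q^{\Omega(K)}$.*

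*Proof.* Add together the functions with the same split. This leaves at most $r2^{2d}<2^\ell$ summands, each of rank at most $(Sq)^{C'n_{j-1}}$ for a constant $C'$.

By Theorem 3.2, one of these bounds exceeds $q^{\eta n_j^{1/r}}=q^{\eta Kn_{j-1}}$. Hence $Sq>q^{\eta K/C'}$. ∎

## 5 Size Lower Bounds I: Lifted Subset Sum

*Proof of Theorem 2.* Choose the largest $K$ with $q^3\le n$. Since $\log q$ is a polynomial in $K$, we have $q=n^{\Omega(1)}$ and $K=(\log n)^{\Omega(1)}$.

Let $Q=\sum_j\langle a_j,b_j\rangle$, computed over the integers with representatives $0,\dots,m-1$, and put $U=\nu\ell m^2$. On one-hot inputs, $Q$ takes values in $\{0,\dots,U\}$. It is given there by a quadratic form in the block variables with coefficients in $\{0,\dots,U\}$.

For large $K$ we have $2dq^2+U\le n$. Use some of the $x_i$ as block variables, reserve $U$ others and set them to $1$, and set the rest to $0$.

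A term $c\,x_ix_{i'}$ is obtained by setting $z_{ii'ww}=1$ for $c$ reserved indices $w$. A constant $k\le U$ is obtained by setting $z_{wwww}=1$ for $k$ reserved indices. All other $z$-variables are set to $0$. Thus every $Q+k-\beta$, for $0\le k\le U$, is a Boolean restriction of the instance.

The multiplier of the instance in a $(\delta,\Delta)$-refutation of size $S$ therefore restricts to polynomials $g_k$ with

$$g_k=\frac1{Q+k-\beta}$$

on one-hot inputs. They obey the same bounds on size, depth and individual degree.

Unsatisfiability gives $\beta\notin\{0,\dots,n^4\}$. So the Cauchy matrix $\big(1/(y+k-\beta)\big)_{0\le y,k\le U}$ is defined and invertible. It follows that $\chi=\omega^Q$ is a linear combination of the $g_k$.

Apply Lemma 4.1 to each $g_k$ and fix $s=0$. For each resulting function take $I=[N_j]$, and let $J$ consist of the entries of $b_j$ outside the blocks $\mathcal Z$. Then $|I|+|J|\ge(2-\gamma_0/2)N_j\ge(1+\gamma_0/2)N_j$. Corollary 4.2 gives $S\ge q^{\Omega(K)}=n^{(\log n)^{\Omega(1)}}$. ∎

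## 6 Size Lower Bounds II: CNF Formulas

### 6.1 The Hard Formulas

Take copies of $F_{n_1},\dots,F_{n_r}$ on disjoint variables $z_{j,v}$. We lift their disjunction by the gadget

$$z_{j,v}=\mathbf 1\big[\langle a_{j,v},b_{j,v}\rangle=s_{j,v}\text{ in }\mathbb Z_m\big]. \tag{3}$$

The CNF $\Phi_{r,K}$ uses only the block variables. It has two kinds of clauses.

- **Block clauses.** For every block $B$, include $\bigvee_wx_{B,w}$, and $\neg x_{B,w}\vee\neg x_{B,w'}$ for all $w\ne w'$.
- **Lifted clauses.** Choose a clause $C_j\in F_{n_j}$ for each $j$. Choose an assignment $\pi$ to the triples $(a_{j,v},b_{j,v},s_{j,v})$ of the variables in these clauses, such that every $C_j$ is false under (3). Include the disjunction of all $x_{B,w}$ for which the value $w$ disagrees with $\pi$.

On a one-hot input, a lifted clause is false exactly when the input agrees with its $\pi$. Every one-hot input falsifies a clause of each $F_{n_j}$, and hence falsifies a lifted clause. Thus $\Phi_{r,K}$ is unsatisfiable.

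Each $\pi$ assigns at most $3r(2\ell+1)$ residues. So $\Phi_{r,K}$ has size $q^{O(r)}$, with an absolute implied constant.

### 6.2 Lifting Degree to Size

**Theorem 6.1.** *Every $(\delta,\Delta)$-refutation of $\Phi_{r,K}$ has size $q^{\Omega(K)}$.*

*Proof.* Evaluate a refutation of size $S$ on one-hot inputs. The Boolean axioms and block clauses vanish, leaving

$$1=\sum g_\pi\mathbf 1_\pi .$$

The sum runs over the lifted clauses, and $\mathbf 1_\pi$ indicates agreement with $\pi$. This indicator is a product of functions of single blocks.

Let $\alpha_j$ be the function given by Corollary 2.3 for $F_{n_j}$. Put $\alpha=\prod_j\alpha_j$, viewed as a function of $(a,b,s)$ through (3). Wherever $\mathbf 1_\pi=1$, all the corresponding $f_{C_j}$ equal $1$. Therefore

$$\alpha=\sum g_\pi\mathbf 1_\pi\prod_j(f_{C_j}\alpha_j).$$

Expand the last product in the variables $y_{j,v}=1-2z_{j,v}$. It has at most $2^\nu$ monomials $y^T$, and each omits more than $\gamma_0n_j$ variables of **every** level $j$.

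Now apply Lemma 4.1 to each $g_\pi$. We find that $\alpha$ is a sum of $q^{O(1)}$ functions of the form

$$\Big(\sum uv\Big)\mathbf 1_\pi\,y^T, \tag{4}$$

each with its own $j$ and $\mathcal Z$, and with $(Sq)^{O(n_{j-1})}$ products in the inner sum.

For such a function, let $I$ consist of the entries of the segments $a_{j,v}$ with $(j,v)\notin T$. Let $J$ consist of the entries of $b_j$ outside $\mathcal Z$. Then

$$|I|+|J|\ge\gamma_0N_j+(1-\gamma_0/2)N_j=(1+\gamma_0/2)N_j .$$

Absorb into $u$ the factors of $\mathbf 1_\pi$ on left blocks of level $j$. Absorb the other factors, and $y^T$, into $v$. Then $u$ does not depend on the entries $J$ of $b_j$, and $v$ does not depend on the entries $I$ of $a_j$. So for each fixed $s$, the function (4) has rank $(Sq)^{O(n_{j-1})}$ at $(j,I,J)$.

Finally we recover $\chi$ from $\alpha$. For each $(j,v)$,

$$\sum_{s_{j,v}}\omega^{s_{j,v}}=0,\qquad\sum_{s_{j,v}}\omega^{s_{j,v}}y_{j,v}=-2\,\omega^{\langle a_{j,v},b_{j,v}\rangle}.$$

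Only the top monomial of $\alpha$ survives these sums, and its coefficient is $1$. Hence

$$\sum_{s\in\mathbb Z_m^\nu}\omega^{\sum_{j,v}s_{j,v}}\,\alpha(a,b,s)=(-2)^\nu\chi(a,b).$$

There are $m^\nu\le q$ values of $s$, so Corollary 4.2 applies. ∎

*Proof of Theorem 1.* Consider all pairs $r,K\ge2$ with $q^r\le n$. There are at most $\log^2n$ of them. Write their formulas $\Phi_{r,K}$ on disjoint variables and introduce a selector $w_{r,K}$ for each. Let $\Psi_n$ consist of the clause $\bigvee w_{r,K}$ and all clauses $\neg w_{r,K}\vee C$ with $C\in\Phi_{r,K}$. This CNF is unsatisfiable and constructible in time $\mathrm{poly}(n)$.

Given $\delta$ and $\Delta$, take $r$ as in Section 4 and the largest admissible $K$. Then $q=n^{\Omega(1)}$ and $K=(\log n)^{\Omega(1)}$. Set $w_{r,K}=1$ and set all other variables outside $\Phi_{r,K}$ to $0$. This turns a $(\delta,\Delta)$-refutation of $\Psi_n$ into one of $\Phi_{r,K}$ without increasing its size. Theorem 6.1 completes the proof. ∎

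## 7 The Earlier Argument for Individual Degree Two

We explain why Theorem 2 needed a new proof. This section uses the notation of Section 6 of the December 2024 arXiv version of [HLT24].

The word $w$ there has length $d$ and total sum zero. It has $k$ positive entries, all equal to $h$, and its negative entries have absolute value at most $h$. Consider

$$P=\prod_{i\in P_w}\ \sum_\sigma x^{(i)}_\sigma f^{(i)}_\sigma .$$

Each negative interval meets one or two positive intervals. So $P$ has individual degree at most two and is homogeneous of degree between $d$ and $2d$. Expanding each $f^{(i)}_\sigma$ gives a polynomial-size homogeneous formula of product-depth two.

The derivatives of $P$ by the $2^{hk}$ set-multilinear monomials in the positive variables are the products $\prod_if^{(i)}_{\sigma_i}$. On one-hot assignments to the negative variables, these are indicators of distinct points. They are linearly independent, so $\mathsf{APP}_{k,n_0}(P)\ge2^{hk}$.

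That paper extends two residue lemmas to degrees between $d$ and $\delta d$. Together, they would turn this value of $\mathsf{APP}$ into a superpolynomial lower bound for $P$. They therefore cannot both hold for $\delta\ge2$.

The example does not affect the case $\delta=1$ and does not contradict the statement of their theorem. Theorem 2 establishes its superpolynomial conclusion for every constant $\delta$, with a smaller exponent.

## 8 Conclusion

Constant-depth IPS has explicit hard CNFs at every constant individual degree. The argument uses a number of scales proportional to $\delta\Delta$, which is what limits the individual degree it can reach.

The next questions are whether logarithmic individual degree can be handled, and whether the depth restriction can be removed already for $\delta=2$. Lower bounds for CNFs with no restriction on individual degree remain the main open problem.
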